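\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\D}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Int}{int}

\title{The least entropy of an isotopy class of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed connected hypersurface in Euclidean space can be isotoped so that its entropy is at most that of the circle, up to an arbitrarily small error. We also compute the infimum of the entropy over the isotopy class for all hypersurfaces of dimension at most five and, in every dimension, for those that are simply connected or require surgeries of large index. It is the entropy of a round cylinder, and a surgery invariant decides which one.
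\end{abstract}

\maketitle

\section{Introduction}
The \emph{Gaussian area} of an $m$-dimensional submanifold $\Sigma$ of Euclidean space, with center $x_0$ and scale $\tau>0$, is
$$
F_{x_0,\tau}[\Sigma]=(4\pi\tau)^{-\frac m2}\int_\Sigma e^{-\frac{|x-x_0|^2}{4\tau}}\,d\mathcal H^m,
$$
and its Colding--Minicozzi \emph{entropy} \cite{CM} is $\lambda[\Sigma]=\sup_{x_0,\tau}F_{x_0,\tau}[\Sigma]$. This quantity does not increase along a mean curvature flow (MCF) \cite{Huisken}. Write $\lambda_k=\lambda[\Sp^k]=\lambda[\Sp^k\times\R^{l}]$. Stone \cite{Stone} found that
$$
2>\sqrt{2\pi/e}=\lambda_1>4/e=\lambda_2>\lambda_3>\cdots\to\sqrt2 .
$$

A long line of work shows that a closed hypersurface $\Sigma\subset\R^{n+1}$ of small entropy is topologically simple. One always has $\lambda[\Sigma]\geq\lambda_n$, as conjectured in \cite{CIMW} and proved by Bernstein--Wang \cite{BWInvent} and Zhu \cite{Zhu}. Bernstein and Wang showed that a connected $\Sigma$ with $\lambda[\Sigma]\leq\lambda_{n-1}$ is isotopic to the round sphere when $n=2$ \cite{BWDuke} and, by means of their topological uniqueness theorem for self-expanders \cite{BWExp}, when $n=3$ \cite{BWIso}. Chodosh--Choi--Mantoulidis--Schulze \cite{CCMS} and Daniels-Holgate \cite{DH} raised the threshold in this low entropy Schoenflies theorem for three-spheres from $\lambda_2$ to $\lambda_1$. Chodosh--Mantoulidis--Schulze \cite{CMS} classified the hypersurfaces with $\lambda\leq\lambda_{n-2}$ for $n=4,5$. For closed self-shrinkers of any dimension, Hershkovits--White \cite{HWEnt} bounded the entropy from below in terms of homology.

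All of these results address the question of how much entropy a given topology costs. That is, they give lower bounds related to
$$
\lambda_*[\Sigma]=\inf\set{\lambda[\Sigma']\colon \Sigma'\mbox{ is isotopic to }\Sigma\mbox{ in }\R^{n+1}}.
$$
One might expect $\lambda_*$ to be large when $\Sigma$ is complicated or badly knotted. Our first result is that it never is.

\begin{thm}\label{UpperThm}
For $n\geq2$, every closed connected hypersurface $\Sigma\subset\R^{n+1}$ satisfies
$$
\lambda_*[\Sigma]\leq\lambda[\Sp^1\times\R^{n-1}]=\sqrt{2\pi/e}.
$$
\end{thm}

Our second result identifies $\lambda_*$. A \emph{$j$-surgery} attaches a handle of index $j$, inside $\R^{n+1}$, to either side of a hypersurface; see Section \ref{SurgerySubsec}. The \emph{handle dimension} $\hd(\Sigma)$ is the least $d$ for which $\Sigma$ can be obtained from the empty set by isotopies and $j$-surgeries with $j\leq d$.

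\begin{thm}\label{MainThm}
For $n\geq 2$, let $\Sigma\subset\R^{n+1}$ be a closed connected hypersurface and let $d=\hd(\Sigma)$. Then $d\leq n-1$ and
$$
\lambda_*[\Sigma]\leq\lambda[\Sp^{n-d}\times\R^d].
$$
Equality holds in each of the following cases:
\begin{enumerate}
\item $n\leq5$;
\item $\Sigma$ is simply connected;
\item $2d\geq n+3$.
\end{enumerate}
\end{thm}

We expect that equality always holds, but we have not proved it when $n\geq6$, $\pi_1(\Sigma)\neq1$ and $2d\leq n+2$. In that case $\lambda_*[\Sigma]$ lies in $[\lambda_n,\lambda_{n-d}]$, an interval of length $O(1/n)$. Proposition \ref{ApproxProp} is a weaker form of the lower bound which has no exceptions.

We now give some applications. By Theorem \ref{UpperThm}, an entropy bound larger than $\lambda_1$ places no restriction on the isotopy class. In particular, the threshold of \cite{CCMS,DH} cannot be raised at all without settling the Schoenflies problem.

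\begin{cor}
The following are equivalent:
\begin{enumerate}
\item Every smoothly embedded three-sphere in $\R^4$ is isotopic to $\Sp^3$.
\item For some $\epsilon>0$, this is true of those with entropy less than $\lambda_1+\epsilon$.
\end{enumerate}
\end{cor}

In low dimensions Theorem \ref{MainThm} is very explicit.

\begin{cor}
One has $\lambda_*=\sqrt{2\pi/e}$ for every closed connected surface of positive genus in $\R^3$. The same holds for every closed connected hypersurface in $\R^4$ that is not diffeomorphic to $\Sp^3$ or to a connected sum of copies of $\Sp^1\times\Sp^2$.
\end{cor}

\begin{proof}
A connected hypersurface with $\hd=0$ is a sphere, and one with $\hd=1$ bounds an abstract orientable manifold made of $0$- and $1$-handles. So $\hd=n-1$ in both cases.
\end{proof}

Finally, in every dimension the larger values of $\lambda_*$ are quantized, and the constant in Theorem \ref{UpperThm} is optimal.

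\begin{cor}
On closed connected hypersurfaces in $\R^{n+1}$, $\lambda_*$ takes each of the values $\lambda_1,\dots,\lambda_n$. It takes no other value if $n\leq5$, and no other value above $\lambda_{\lfloor (n-1)/2\rfloor}$ if $n\geq6$.
\end{cor}

\begin{proof}
The second sentence follows from Theorem \ref{MainThm}, as $\lambda_*>\lambda_{\lfloor (n-1)/2\rfloor}$ forces $2\hd\geq n+3$. The round sphere gives $\lambda_n$. For $1\leq d\leq n-1$, let $\Sigma\cong T^d\times\Sp^{n-d}$ bound a tubular neighborhood of a torus $T^d\subset\R^{d+1}\subset\R^{n+1}$. Then $\hd(\Sigma)\leq d$, so $\lambda_*[\Sigma]\leq\lambda_{n-d}$. If this were strict, Proposition \ref{ApproxProp} would give $\tilde\Sigma$ with $\hd(\tilde\Sigma)\leq d-1$ and a degree one map $\tilde\Sigma\to\Sigma$. The trace of the surgeries is an $(n+1)$-manifold $W$ with boundary $\tilde\Sigma$ and handles of index at most $d-1\leq n-2$. Hence $H^1(W)\cong H^1(\tilde\Sigma)$, and all $d$-fold products of these classes vanish. This is impossible, since a degree one map is injective on cohomology.
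\end{proof}

The upper bounds come from a surgery theorem for entropy. It is modeled on the surgery theorems for positive scalar curvature \cite{GL} and for the Yamabe invariant \cite{ADH}; the effect on entropy of cutting a neck of a flow was studied in \cite{MW}. For $n\leq5$ the lower bound rests on the generic flows of \cite{CMS} and on work of Bamler--Lai \cite{BL}; see \cite{DHS,SWX} for another way to extract surgeries from such flows. In higher dimensions we do not try to perturb away the non-cylindrical singularities. We show instead that every critical point of a regularized level set function either is modeled on a convex flow or has a critical value that moves very slowly. A level that drifts at a small constant rate crosses the slow critical values in only one direction, and this is enough for the topology.

The paper is organized as follows. Section \ref{NotationSec} collects definitions and the results we quote. Section \ref{SurgerySec} proves the surgery theorem and Section \ref{ElimSec} shows that $\hd\leq n-1$; together they give Theorem \ref{UpperThm}, without any use of the flow. Section \ref{FlowSec} studies the regularized level set flow. Sections \ref{ApproxSec} and \ref{SimplySec} turn this analysis into bounds on $\hd$, and Section \ref{ProofSec} concludes. An appendix contains a rigidity lemma for singular self-shrinkers.

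\section{Background and notation}\label{NotationSec}

\subsection{Basic notions}
Manifolds and maps are smooth, corners are rounded without comment, and homology has integer coefficients. A \emph{closed hypersurface} is compact, embedded and without boundary. It may be disconnected or empty, and $\lambda[\emptyset]=0$. It is the common boundary of two closed regions, its \emph{sides}, one of which is compact.

If $\Sigma$ is $m$-dimensional, $\Psi$ is an $L$-bi-Lipschitz map defined on a set $U$, and $x\in U$, then a change of variables gives
\begin{equation}\label{BiLipEqn}
F_{\Psi(x),\tau}[\Psi(\Sigma\cap U)]\leq L^{2m}F_{x,L^2\tau}[\Sigma]\leq L^{2m}\lambda[\Sigma].
\end{equation}

\subsection{Surgery}\label{SurgerySubsec}
Let $\Sigma\subset\R^{n+1}$ be a closed hypersurface with sides $X$ and $Y$, and let $0\leq j\leq n+1$. Let $D\subset Y$ be an embedded $j$-disk that meets $\Sigma$ transversally and exactly along $\partial D$. Thicken $D$ to a handle $h\cong D^j\times D^{n+1-j}$ in $Y$. We say that $\partial(X\cup h)$ is obtained from $\Sigma$ by a \emph{$j$-surgery} along $D$. Thus a $0$-surgery adds a small sphere. A $j$-surgery is undone by the $(n+1-j)$-surgery along the cocore of $h$.

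If a compact region is a cobordism from $\Sigma$ to $\Sigma'$, then a handle decomposition of it on $\Sigma$ gives a sequence of surgeries from $\Sigma$ to $\Sigma'$ with the same indices. We use this together with the following theorem of Wall.

\begin{thm}[\cite{Wall}]\label{WallThm}
Let $V$ be a compact connected cobordism from $\partial_-V$ to $\partial_+V$. If $(V,\partial_-V)$ is $r$-connected and $r\leq\dim V-4$, then $V$ has a handle decomposition on $\partial_-V$ with no handles of index at most $r$.
\end{thm}

Surgeries also arise from families of functions. Call $f\colon\R^{n+1}\times[0,T]\to\R$ \emph{generic} if $\set{f=0}$ is a compact regular level set on which $t$ is a Morse function with distinct critical values in $(0,T)$. The critical points are the points where $f=0$ and $\nabla f=0$, with $\nabla$ the spatial gradient. Suppose $\pm\partial_tf>0$ at such a point. As $t$ \emph{decreases} through the critical value, the region $\set{\pm f(\cdot,t)\leq0}$ gains a handle whose index is the number of negative eigenvalues of $\pm\nabla^2f$.

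\subsection{Cylindrical singularities}
A \emph{cylinder} in $\R^{m+1}$ is a rotation of $\Sp^l_{\sqrt{2l}}\times\R^{m-l}$, $1\leq l\leq m$, with multiplicity one. A singular point of a flow is \emph{cylindrical} if a tangent flow there is a shrinking cylinder. An ancient flow is \emph{asymptotically cylindrical} if one of its blow-downs is a shrinking cylinder, in which case the blow-down is unique \cite{CIM,CMUniq,BL}. We say that a closed hypersurface has a \emph{cylindrical flow} if it is the initial condition of a unit-regular integral Brakke flow whose singular points are all cylindrical.

The next theorem collects Theorems 1.2, 1.10, 1.15 and Corollary 1.16 of Bamler--Lai \cite{BL}; the last of these uses \cite{HWFat}.

\begin{thm}\label{BLThm}
The following hold in every dimension.
\begin{enumerate}
\item An asymptotically cylindrical flow is smooth and convex until it becomes extinct.
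\item Let smooth flows $\cM_i$ converge to a Brakke flow $\cM$, and let $X_i\in\cM_i$ converge to a cylindrical singular point $X$ of $\cM$. Then $\mathbf H(X_i)\neq0$ for large $i$. The rescalings of $\cM_i$ about $X_i$ by $|\mathbf H(X_i)|$ subconverge smoothly, for $t\leq0$, to an asymptotically cylindrical flow, whose cylinder has entropy at most the density of $\cM$ at $X$.
\item If $\Sigma$ has a cylindrical flow $\cM$, then the level set flow, the innermost flow and the outermost flow of $\Sigma$ all coincide with the support of $\cM$.
\end{enumerate}
\end{thm}

\begin{thm}[\cite{CCMS,CMS}]\label{CMSThm}
If $2\leq n\leq5$ and $\Sigma\subset\R^{n+1}$ is a closed hypersurface with $\lambda[\Sigma]\leq\lambda_1$, then there are arbitrarily small $C^\infty$ graphs over $\Sigma$ that have cylindrical flows.
\end{thm}

\section{Surgery and entropy}\label{SurgerySec}
In this section we show that a $j$-surgery costs no more entropy than the tube it inserts.

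\begin{prop}\label{SurgeryProp}
If $\Sigma'$ is obtained from a closed hypersurface $\Sigma\subset\R^{n+1}$ by a $j$-surgery with $0\leq j\leq n-1$, then
$$
\lambda_*[\Sigma']\leq\max\set{\lambda_*[\Sigma],\lambda_{n-j}}.
$$
\end{prop}

The difficulty is the junction between the tube and $\Sigma$. We spread it over many scales, so that at each scale it resembles a round cone. The first lemma implies that no such cone has more entropy than the cylinder.

\begin{lem}\label{GaussLem}
For $k\geq1$ and $a\in\R^{k+1}$, let $G(r)=F_{a,1}[\Sp^k_r]$, where $\Sp^k_r$ is the sphere of radius $r$ about the origin. There is an $r_0>0$ such that
$$
G(r)\leq\lambda_k\,e^{-\frac{(r-r_0)^2}{4}}\quad\mbox{for all }r>0.
$$
\end{lem}

\begin{proof}
We have $G(r)=c\,e^{-r^2/4}r^k\phi(|a|r/2)$, where $\phi(x)=\int_{\Sp^k}e^{x\omega_1}\,d\omega$. We claim that $x^k\phi(x)$ is log-concave for $x>0$. This is a known property of Bessel functions, and we include a proof.

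Put $p=x(\log\phi)'$ and $q=x^2(\log\phi)''$, so that the claim reads $q\leq k$. Both functions vanish at $0$. They are positive for $x>0$, because $(\log\phi)''$ is a variance. From $\phi''+\frac kx\phi'=\phi$ one obtains
$$
xp'=p+q,\qquad xq'=(2-k)q+(k-2q)p .
$$
At a first point where $q=k$ we would have $0\leq xq'=k(2-k-p)$. This is impossible if $k\geq2$. If $k=1$, then $x(p-q)'=2pq>0$, so $p>q=1$ at that point and it is again impossible. This proves the claim.

Consequently $(\log G)''\leq-\frac12$. The function $G$ has a maximum at some $r_0>0$, and $G(r_0)\leq\lambda_k$ by the definition of entropy. Integrating twice from $r_0$ gives the lemma.
\end{proof}

\begin{lem}\label{ModelLem}
For $k\geq1$ and $\epsilon>0$ there is a smooth convex curve $\gamma\subset\set{(r,z)\colon r>0,\,z\geq0}$, made of a vertical half-line, a compact arc and a half-line in the $r$-axis, for which
$$
\Upsilon=\set{(y,z)\in\R^{k+1}\times\R\colon(|y|,z)\in\gamma}
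$$
satisfies $\lambda[\Upsilon]\leq\lambda_k+\epsilon$.
\end{lem}

\begin{proof}
Fix a smooth nondecreasing function $\theta$ equal to $0$ on $(-\infty,0]$ and to $\frac\pi2$ on $[1,\infty)$. For small $h>0$ define $\gamma$ by
$$
r(\sigma)=\exp\int_0^\sigma\sin\theta(h\xi)\,d\xi,\qquad z(\sigma)=\int_\sigma^\infty r(\xi)\cos\theta(h\xi)\,d\xi .
$$
The velocity is $r(\sin\theta,-\cos\theta)$. So $r$ and $z$ are monotone along $\gamma$, and the curvature is at most $Ch/r$. We use only these two properties. They are invariant under dilation, so it is enough to estimate the Gaussian area at scale one,
$$
F_{(a,z_0),1}[\Upsilon]=(4\pi)^{-\frac12}\int_\gamma G(r)\,e^{-\frac{(z-z_0)^2}4}\,ds .
$$

Since $G(r)\leq Cr^k$ and $ds\leq|dr|+|dz|$, the part of $\gamma$ with $r\leq\sqrt h$ contributes at most $C\sqrt h$. The remaining part $\gamma'$ is connected and has curvature at most $C\sqrt h$. By Lemma \ref{GaussLem} it contributes at most $\lambda_kF_{(r_0,z_0),1}[\gamma']$. By monotonicity, $\gamma'$ meets the coordinate square of side $2R$ about $(r_0,z_0)$ in at most one arc, of length at most $4R$. This controls the Gaussian tails uniformly. For fixed $R$ the arc becomes straight as $h\to0$. Hence $F_{(r_0,z_0),1}[\gamma']\leq1+o(1)$ as $h\to0$, uniformly in the center and the dilation.
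\end{proof}

\begin{proof}[Proof of Proposition \ref{SurgeryProp}]
An ambient isotopy of $\Sigma$ carries the surgery disk $D$ with it. So it suffices to prove the inequality with $\lambda[\Sigma]$ in place of $\lambda_*[\Sigma]$. Let $k=n-j\geq1$.

After an isotopy, $D$ is a union of segments normal to $\Sigma$ near $\partial D$. Prolong these slightly to get an open disk $\tilde D\supset D$. Let $z$ be a smooth function on $\tilde D$ that is positive on $\Int D$, negative off $D$, and equal to the signed distance near $\partial D$. Let $e_1,\dots,e_{k+1}$ be an orthonormal frame of the Euclidean normal bundle of $\tilde D$. Along $\partial D$ it is tangent to $\Sigma$. Using the exponential map of an auxiliary metric in which $\Sigma$ is totally geodesic, set
$$
\Phi(p,y)=\exp_p\Big(\sum y_le_l(p)\Big).
$$
After shrinking $\tilde D$, and for small $\rho$, the map $\Phi$ embeds $\tilde D\times B_\rho$ and $\Phi^{-1}(\Sigma)=\partial D\times B_\rho$. Along $\tilde D\times\set0$ its differential is a Euclidean isometry.

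Fix $\epsilon>0$ and take $\Upsilon$ from Lemma \ref{ModelLem}. For large $i$,
$$
\Sigma_i=\big(\Sigma\setminus\Phi(\partial D\times B_\rho)\big)\cup\Phi\big(\set{(p,y)\colon|y|<\rho,\ (y,z(p))\in i^{-1}\Upsilon}\big)
$$
is a smooth hypersurface isotopic to $\Sigma'$. As $k\geq1$, we have $\mathcal H^n(\Sigma_i\setminus\Sigma)\to0$.

Each $p\in\R^{n+1}$ has a neighborhood with a $(1+\epsilon)$-bi-Lipschitz chart, independent of $i$, in which $\Sigma_i$ lies, for large $i$, in a hypersurface of entropy at most $\lambda_k+\epsilon$. If $p\notin D$, this hypersurface is a hyperplane. If $p\in\Int D$, use $\Phi$ and coordinates on $D$ that are orthonormal at $p$; it is then $\R^j\times\Sp^k_{1/i}$. If $p\in\partial D$, take $z$ as one of these coordinates; it is then $\R^{j-1}\times i^{-1}\Upsilon$.

Cover a compact neighborhood of $\Sigma\cup D$ by finitely many such charts. By \eqref{BiLipEqn} there are $C,\rho_0>0$ such that, for large $i$ and all $x$ and $\tau$,
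$$
F_{x,\tau}[\Sigma_i]\leq(1+\epsilon)^{2n}(\lambda_k+\epsilon)+C\tau^{-\frac n2}e^{-\frac{\rho_0^2}{4\tau}} .
$$
Choose $\tau_0$ so that the last term is at most $\epsilon$ for $\tau\leq\tau_0$. For $\tau\geq\tau_0$,
$$
F_{x,\tau}[\Sigma_i]\leq\lambda[\Sigma]+(4\pi\tau_0)^{-\frac n2}\mathcal H^n(\Sigma_i\setminus\Sigma).
$$
Let $i\to\infty$ and then $\epsilon\to0$.
\end{proof}

\section{Elimination of surgeries of index $n$}\label{ElimSec}
An $n$-surgery creates two nearby parallel sheets and is not covered by Proposition \ref{SurgeryProp}. We show that it is never needed, provided handles are attached to both sides.

\begin{prop}\label{ElimProp}
For $n\geq2$, a closed connected hypersurface $\Sigma\subset\R^{n+1}$ has $\hd(\Sigma)\leq n-1$.
\end{prop}

For $n\geq 3$ the main step is the following.

\begin{lem}\label{ArcLem}
Let $n\geq3$. If $\Sigma'$ is obtained from a closed connected $\Sigma$ by a $1$-surgery, then $\Sigma$ is obtained from $\Sigma'$ by isotopies and surgeries of index $2$ and $n-1$.
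\end{lem}

\begin{proof}
Let $\alpha$ be the surgery arc, and join its ends by an embedded arc $\beta\subset\Sigma$. Choose a thin annulus that has $\alpha\cup\beta$ as one boundary component, leaves $\Sigma$ transversally along $\beta$, and is otherwise disjoint from $\Sigma$. In $\R^{n+1}$ circles are unknotted, and $\pi_1(\Sp^{n-1})=1$. So this annulus is isotopic to a planar one, and it extends to an embedded disk $E$ with $\partial E=\alpha\cup\beta$. We may assume that $\Int E$ meets $\Sigma$ transversally in finitely many circles.

A $2$-surgery along the subdisk of $E$ bounded by an innermost circle removes that circle. Repeating this gives a hypersurface $\Sigma_1$ with $E\cap\Sigma_1=\beta$. These surgeries take place away from $\alpha$. So they also transform $\Sigma'$ into the result $\Sigma_1'$ of the $1$-surgery on $\Sigma_1$ along $\alpha$.

The part of $E$ outside the $1$-handle is the core of a $2$-handle that cancels it. Hence a $2$-surgery takes $\Sigma_1'$ to a hypersurface isotopic to $\Sigma_1$. Finally, $(n-1)$-surgeries undo the passage from $\Sigma$ to $\Sigma_1$.
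\end{proof}

\begin{proof}[Proof of Proposition \ref{ElimProp}]
Suppose $n\geq3$. The compact side of $\Sigma$ is connected, so it has a handle decomposition on $\Sigma$ that is ordered by index and has no $0$-handles. Let $\Sigma'$ be the level reached after the $1$-handles. Reading the remaining handles backwards shows that $\hd(\Sigma')\leq n-1$. The levels between $\Sigma$ and $\Sigma'$ are connected, so Lemma \ref{ArcLem}, applied to each $1$-handle, gives $\hd(\Sigma)\leq n-1$.

For $n=2$ the argument is classical; compare \cite{Fox}. If a closed surface in $\R^3$ has a component of positive genus, the loop theorem provides a surgery disk with essential boundary. The $2$-surgery along it lowers the sum of the squares of the genera of the components. After finitely many steps only spheres remain. By Alexander's theorem they can be deleted by $3$-surgeries, innermost first. The reversed sequence has indices $0$ and $1$.
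\end{proof}

\section{Critical points of the regularized level set flow}\label{FlowSec}
In this section and the next two, $\Sigma\subset\R^{n+1}$ is closed and connected, $\Omega$ is its compact side, and $d$ is an integer with
\begin{equation}\label{HypEqn}
0\leq d\leq n-2\quad\mbox{and}\quad\lambda[\Sigma]<\lambda_{n-d-1}.
\end{equation}
Our aim is to show that $\hd(\Sigma)\leq d$. By a \emph{critical point} of a function $u(x,t)$ we mean a point where $\nabla u=0$. It is \emph{admissible} if $\partial_tu\neq0$ there and at least $n+1-d$ eigenvalues of $\nabla^2u$ have the same sign as $\partial_tu$.

\begin{prop}\label{FlowProp}
For every sufficiently small $\delta>0$ there is a $T>0$ with the following property. For each $\eta>0$ there is a smooth function $u\colon\R^{n+1}\times[0,T]\to\R$ such that:
\begin{enumerate}
\item The set $\set{u\leq\delta}$ is compact and misses $\set{t=T}$. The set $\set{|u(\cdot,0)|\leq\delta}$ is a tubular neighborhood of $\Sigma$ on which $u(\cdot,0)$ is the signed distance, negative in $\Omega$.
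\item Every critical point with $|u|\leq\delta$ and $|\partial_tu|\geq\eta$ is admissible.
\item If $\Sigma$ has a cylindrical flow, then every critical point with $u=0$ is admissible.
\end{enumerate}
\end{prop}

By compactness, these properties survive $C^2$-small perturbations of $u$ with compact support in $\set{t>0}$. So in applications we may assume that any finitely many of the functions $u-c\pm\eta t$ with $|c|+\eta T\leq\delta$, and also $u$ itself, are generic.

We use the regularization of Evans--Spruck \cite{ES}. Let $u_0$ be a smooth function that equals the signed distance within distance $2\delta$ of $\Sigma$, satisfies $|u_0|\geq2\delta$ elsewhere, and equals $3\delta$ outside a compact set. Let $u^\epsilon$ be the bounded smooth solution of
\begin{equation}\label{RegEqn}
\partial_tu=\Delta u-\frac{\nabla^2u(\nabla u,\nabla u)}{\epsilon^2+|\nabla u|^2},\qquad u(\cdot,0)=u_0 .
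\end{equation}
The graphs $N^\epsilon_t\subset\R^{n+1}\times\R$ of $u^\epsilon(\cdot,t)/\epsilon$ form a MCF with bounded gradient and curvature. Let $w>0$ be the vertical component of the upward unit normal. Fix $\Lambda$ with $\lambda[\Sigma]<\Lambda<\lambda_{n-d-1}$.

\begin{lem}\label{EstLem}
If $\delta$ is small, there are $T,C_0,c_0>0$ such that for all small $\epsilon$:
\begin{enumerate}
\item $\set{u^\epsilon\leq\delta}$ lies in a compact subset of $\R^{n+1}\times[0,T)$ that does not depend on $\epsilon$;
\item $|A|\leq C_0\epsilon^{-1}w$ on every $N^\epsilon_t$;
\item $F_{(x,z),\tau}[N^\epsilon_t]\leq\Lambda$ whenever $|z|\leq\frac{3\delta}{2\epsilon}$, $t\leq T$ and $\tau\leq1$;
\item every critical point of $u^\epsilon$ with $|u^\epsilon|\leq\delta$ has $t\geq c_0\epsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $v=\psi(|x|^2+t)$ with $\psi(\sigma)=3\delta-K(1+\sigma)^{-1/4}$, where $K$ is so large that $v(\cdot,0)\leq u_0$. For $v$, the right side of \eqref{RegEqn} equals $2n\psi'+\vartheta(2\psi'+4|x|^2\psi'')$ for some $\vartheta\in(0,1]$. Since $4|x|^2\psi''\geq-5\psi'$, this is at least $(2n-3)\psi'\geq\partial_tv$. So $u^\epsilon\geq v$, and (1) follows.

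(2) At $t=0$ we have $|A|\leq\epsilon^{-1}w|\nabla^2u_0|$. By Ecker--Huisken \cite[Section 4]{EH}, $\sup|A|/w$ is nonincreasing.

(3) Extend the outer unit normal of $\Sigma$ to a compactly supported vector field $V$. The part of $N^\epsilon_0$ in the slab $\set{|z|<2\delta/\epsilon}$ is the image of the corresponding part of $\Sigma\times\R$ under $(x,z)\mapsto(x+\epsilon zV(x),z)$. This map takes the slab onto itself and is $(1+C(\delta+\epsilon))$-bi-Lipschitz. Fix $\Lambda'\in(\lambda[\Sigma],\Lambda)$. By \eqref{BiLipEqn}, for small $\delta$ and $\epsilon$ this part has Gaussian area at most $\Lambda'$ about any center in the slab. For $|z|\leq\frac{3\delta}{2\epsilon}$ and $\tau\leq T+1$, the rest of $N_0^\epsilon$ contributes at most $C\epsilon^{-1}\exp\big(-\frac{\delta^2}{16(T+1)\epsilon^2}\big)$, which tends to $0$. Now apply Huisken's monotonicity formula.

(4) By (2), $|\partial_tu^\epsilon|=\epsilon|H|/w\leq C$. Also by (2), if $(x,t)$ is critical, then $u^\epsilon(\cdot,t)$ varies by at most $C\epsilon^2$ on $B_{c\epsilon}(x)$. Suppose $t\leq\epsilon$ and $|u^\epsilon(x,t)|\leq\delta$. Then $u_0$ is the signed distance on this ball, so it varies by at least $c\epsilon$ there. Hence $c\epsilon\leq C\epsilon^2+2Ct$.
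\end{proof}

Item (2) of the lemma passes to blow-ups at scale $\epsilon$, and it forces them to be asymptotically cylindrical. The mechanism is that a positive Jacobi field grows faster near any other non-flat self-shrinker than near a cylinder. It also underlies the separation estimates of \cite{CMS}.

\begin{lem}\label{AncientLem}
Let $\set{M_t}_{t\leq0}$ be a non-flat smooth MCF of connected properly embedded hypersurfaces in $\R^{m+1}$ with $\sup_t\lambda[M_t]<2$. Suppose that $|A|\leq C_0w$, where $w=\mathbf n\cdot\mathbf e$ for a fixed unit vector $\mathbf e$. Then the flow is asymptotically cylindrical.
\end{lem}

\begin{proof}
On the rescaled flow $\tilde M_s=e^{s/2}M_{-e^{-s}}$, with $\cL=\Delta-\frac12x\cdot\nabla$, we have
\begin{equation}\label{JacobiEqn}
\partial_sw=\cL w+|A|^2w,\qquad w\geq C_0^{-1}e^{\frac s2}|A| .
\end{equation}
Along any sequence $s_i\to-\infty$, the $\tilde M_{s_i}$ subconverge to a self-shrinking integral varifold $\Gamma$ of entropy in $(1,2)$, which is cyclic mod $2$ \cite{WhiteCyc}. The singular set of $\Gamma$ has dimension at most $m-3$, and $\reg\Gamma$ is connected and has multiplicity one; see \cite[Section 2]{CMS}. In particular $\reg\Gamma$ is not flat. By \cite{WhiteReg}, the flows $\tilde M_{s_i+s}$ converge to the static flow smoothly on compact subsets of $\reg\Gamma\times\R$.

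Let $G_s(\sigma)$ be the set of $p\in\tilde M_s$ such that $|p|\leq\sigma^{-1}$, $|A|(p)\geq\sigma$, and $|A|\leq\sigma^{-1}$ on $\tilde M_s\cap B_\sigma(p)$. By the previous paragraph and an argument by contradiction, there are $\sigma>0$ and an integer $s_0$ with $G_s(2\sigma)\neq\emptyset$ for all $s\leq s_0$. Put $g(s)=\sup_{G_s(\sigma)}w$. By \eqref{JacobiEqn}, $g(s)\geq\sigma C_0^{-1}e^{s/2}$.

For each $i\geq1$ the function $e^{-(\frac12+\frac1i)s}g(s)$ therefore tends to infinity as $s\to-\infty$. So there is an integer $s_i\leq s_0-i$ at which it is larger than at every integer in $(s_i,s_0]$. That is,
\begin{equation}\label{RecordEqn}
g(s_i+l)\leq e^{(\frac12+\frac1i)l}g(s_i)\quad\mbox{for }l=0,1,\dots,i .
\end{equation}
Pick $p_i\in G_{s_i}(\sigma)$ with $w(p_i)\geq\frac12g(s_i)$, and pick $q_i\in G_{s_i}(2\sigma)$. Along a subsequence, $\tilde M_{s_i}\to\Gamma$, $p_i\to p$ and $q_i\to q$. The curvature and entropy bounds imply that $\Gamma$ is regular in $B_\sigma(p)\cup B_{2\sigma}(q)$. So for fixed $l$, points of $\tilde M_{s_i+l}$ that converge to $q$ eventually lie in $G_{s_i+l}(\sigma)$.

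By \eqref{RecordEqn} and the parabolic Harnack inequality, the functions $w(\cdot,s_i+\cdot)/g(s_i)$ subconverge on $\reg\Gamma\times\R$ to a nonnegative solution $w_\infty$ of the equation in \eqref{JacobiEqn}. It satisfies
$$
w_\infty(p,0)\geq\tfrac12,\qquad w_\infty(q,l)\leq e^{\frac l2}\quad\mbox{for }l=0,1,2,\dots,
$$
and so it is positive for $s>0$. Let $U\ni q$ be a smooth connected domain with compact closure in $\reg\Gamma$. Let $\varphi>0$ be its first Dirichlet eigenfunction, with $\cL\varphi+|A|^2\varphi=\mu\varphi$. The maximum principle gives $w_\infty\geq ce^{\mu s}\varphi$ for $s\geq1$, so $\mu\leq\frac12$. As $U$ is arbitrary, $\Gamma$ satisfies \eqref{StabEqn}. By Lemma \ref{ShrinkerLem} it is a cylinder.
\end{proof}

\begin{lem}\label{RankLem}
Let $\set{M_t}_{t\leq0}$ be a smooth asymptotically cylindrical flow in $\R^{n+2}$ whose cylinder has entropy less than $\lambda_{n-d-1}$. Suppose that $\mathbf n\cdot\mathbf e$ is nonnegative and not identically zero on $M_0$. Then the second fundamental form of $M_0$ is semidefinite of rank at least $n+1-d$ at every point.
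\end{lem}

\begin{proof}
The flow is convex by Theorem \ref{BLThm}(1). By the strong maximum principle, $M_t=M_t'\times\R^{n+1-r}$ with $M'_t$ strictly convex of dimension $r$. The blow-down is $\Sp^l\times\R^{n+1-l}$ with $n-d\leq l\leq r$. If $l=r$, then $M_t'$ is closed, so $\mathbf n\cdot\mathbf e$ either changes sign or vanishes identically. Hence $r\geq n+1-d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{FlowProp}]
We take $u=u^\epsilon$ with $\epsilon$ small. Item (1) follows from Lemma \ref{EstLem}(1). Note that at a critical point $\partial_tu=\Delta u$ and $w=1$, and the second fundamental form of $N^\epsilon_t$ is $\epsilon^{-1}\nabla^2u$.

Suppose that (2) fails at critical points $(x_i,t_i)$ of $u^{\epsilon_i}$, where $\epsilon_i\to0$. Rescale $N^{\epsilon_i}$ parabolically by $\epsilon_i^{-1}$ about the corresponding point of the graph. By Lemma \ref{EstLem}(2)--(4), a subsequence converges smoothly to an ancient flow with entropy at most $\Lambda<2$ and with $|A|\leq C_0w$. The entropy bound makes it embedded and of multiplicity one. At the origin $w=1$ and $|H|\geq\eta$. Apply Lemmas \ref{AncientLem} and \ref{RankLem} to the component through the origin. They show that $\nabla^2u^{\epsilon_i}(x_i,t_i)$ converges to a semidefinite form of rank at least $n+1-d$. So $(x_i,t_i)$ is admissible for large $i$, a contradiction.

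Now let $\Sigma$ have a cylindrical flow $\cM$. As $\epsilon\to0$, the functions $u^\epsilon$ converge locally uniformly to the solution $\bar u$ of the level set equation \cite{ES}. By Theorem \ref{BLThm}(3), $\set{\bar u=0}$ is the support of $\cM$, and $\bar u$ changes sign across its regular part. So any limit of the flows $N^\epsilon$ is supported in $\cM\times\R$ and contains its regular part. It has multiplicity one by Lemma \ref{EstLem}(3). Thus $N^\epsilon\to\cM\times\R$. By \cite{WhiteReg} the convergence is smooth near regular points, including those with $t=0$, where the initial data converge smoothly.

Suppose that (3) fails at critical points $(x_i,t_i)$ of $u^{\epsilon_i}$. The corresponding points of the graphs subconverge to a point of $\cM\times\R$. Since $w=1$ at each of them, the limit point is singular, and hence cylindrical. Theorem \ref{BLThm}(2) and Lemma \ref{RankLem} show that, after division by $|\Delta u^{\epsilon_i}|$, the Hessians subconverge to a semidefinite form of rank at least $n+1-d$. This is again a contradiction.
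\end{proof}

\section{Approximation by hypersurfaces of small handle dimension}\label{ApproxSec}
The following consequence of \eqref{HypEqn} holds without any further hypothesis.

\begin{prop}\label{ApproxProp}
Every tubular neighborhood of $\Sigma$ contains a closed hypersurface $\tilde\Sigma$ that is homologous to $\Sigma$ in that neighborhood and has $\hd(\tilde\Sigma)\leq d$.
\end{prop}

\begin{proof}
Take $u$ from Proposition \ref{FlowProp}, with $\delta$ small and $\eta=\frac{\delta}{4T}$. Consider the disjoint regions
$$
X_t=\set{u(\cdot,t)\leq-\tfrac\delta2+\eta t},\qquad Y_t=\set{u(\cdot,t)\geq\tfrac\delta2-\eta t}.
$$
We may assume that the two defining functions are generic and have no critical time in common. Let $t$ decrease from $T$ to $0$. The region $X_t$ gains a handle only at critical points where $\partial_tu>\eta$, and $Y_t$ only at those where $\partial_tu<-\eta$. These points are admissible, so the handles have index at most $d$. Hence the pair $(X_t,Y_t)$ evolves by finitely many steps of three kinds:
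\begin{enumerate}
\item[(a)] a compactly supported ambient isotopy;
\item[(b)] the replacement of one region by a subset of itself;
\item[(c)] the attachment to one region of a $j$-handle, $j\leq d$, disjoint from the other.
\end{enumerate}

We claim that at each stage there is a compact region $Z$ with
$$
X\subset\Int Z,\qquad Z\cap Y=\emptyset,\qquad\hd(\partial Z)\leq d .
$$
At $t=T$ the region $X$ is empty, and we take $Z=\emptyset$. In a step (a) we move $Z$ by the same isotopy. In a step (b) we leave it alone.

In a step (c), suppose that a handle $h$ with core $D$ is attached to $X$. Make $D$ transverse to $\partial Z$. Since $\partial D\subset\Int Z$, the set $P=D\setminus\Int Z$ is a compact $j$-manifold with $\partial P=P\cap\partial Z$. Let $Z'$ be the union of $Z$ and a thin tubular neighborhood of $P$. A handle decomposition of $P$ on $\partial P$ shows that $\partial Z'$ is obtained from $\partial Z$ by surgeries of index at most $j$. The region $Z'$ misses $Y$, and its interior contains $X\cup D$. An ambient isotopy supported away from $Y$ shrinks $X\cup h$ into $\Int Z'$. Applying its inverse to $Z'$ gives the required region. If the handle is attached to $Y$, argue in the same way with the other side of $\partial Z$.

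This proves the claim. Take $\tilde\Sigma=\partial Z$ at $t=0$.
\end{proof}

When $d$ is above the middle dimension, one can pass from $\tilde\Sigma$ to $\Sigma$ by exchanging handles, in the manner of Browder \cite{Browder}.

\begin{prop}\label{LargeProp}
If $d\geq3$ and $2d\geq n+1$, then $\hd(\Sigma)\leq d$.
\end{prop}

\begin{proof}
Let $Z$ be the final region in the previous proof. Its boundary splits the collar $C=\set{|u(\cdot,0)|\leq\frac\delta2}$ into two cobordisms. Take a handle decomposition of $C\setminus\Int Z$ on $\partial Z$, ordered by index, and add to $Z$ all handles of index at most $d$. We still have $\hd(\partial Z)\leq d$. Now $C$ is obtained from $V=C\cap Z$ by attaching cells of dimension at least $d+1$. So $\pi_i(V)\to\pi_i(C)$ is bijective for $i\leq d-1$.

The inner boundary $\Sigma_-$ of $C$ lies in $V$ and is a deformation retract of $C$. Hence $(V,\Sigma_-)$ is $(d-1)$-connected, and in particular $(n-d)$-connected. As $n-d\leq\dim V-4$, Theorem \ref{WallThm} gives a decomposition of $V$ on $\Sigma_-$ with all indices at least $n+1-d$. The dual decomposition on $\partial Z$ has all indices at most $d$. So $\hd(\Sigma)=\hd(\Sigma_-)\leq d$.
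\end{proof}

\section{Simply connected hypersurfaces}\label{SimplySec}
We now treat the remaining values of $d$, still assuming \eqref{HypEqn}.

\begin{prop}\label{SimplyProp}
If $n\geq6$, $2d\leq n$ and $\Sigma$ is simply connected, then $\hd(\Sigma)\leq d$.
\end{prop}

We first find a filling of $\Sigma$ in space-time with no cohomology above degree $d$, and then realize its handles by surgeries. Identify the one-point compactification of $\R^{n+1}\times[0,\infty)$ with the closed $(n+2)$-ball $\D$.

\begin{lem}\label{FillLem}
Under the hypotheses of Proposition \ref{SimplyProp}, $H_j(\Omega)=0$ for $d<j<n-d$. If $d\geq2$, then a parallel copy of $\Sigma$ bounds a compact, connected, simply connected hypersurface $W\subset\D$, transverse to $\partial\D$, with $H^j(W)=0$ for $j>d$.
\end{lem}

\begin{proof}
Let $N=\operatorname{rank}H_d(\Omega)+2$, $c_i=\frac{i\delta}{4N}$ and $\eta=\frac\delta{10NT}$. Take $u$ from Proposition \ref{FlowProp}. For $1\leq i\leq N$ define the space-time regions
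$$
\cX_i=\set{u\leq c_{2i-1}+\eta t},\qquad\cA_i=\set{u\leq c_{2i}-\eta t},\qquad\cW_i=\overline{\cA_i\setminus\cX_i}.
$$
Then $\cX_1\subset\cA_1\subset\cX_2\subset\cdots$. The slices of $\cX_i$ and $\cA_i$ at $t=0$ are copies of $\Omega$, and that of $\cW_i$ is a collar of $\Sigma$. We may assume that all the defining functions are generic.

Sweep out one of these regions by the function $t$ or $-t$. By Morse theory on manifolds with boundary, the homotopy type of the part swept out changes only when the slice gains a handle, and then a cell of the same index is attached. For $\cX_i$ with $t$ decreasing, and for $\cA_i$ and $\cW_i$ with $t$ increasing, this happens only at critical points with $|\partial_tu|>\eta$. These are admissible. Therefore:
\begin{enumerate}
\item[(i)] $\cX_i$ has the homotopy type of a finite complex of dimension at most $d$;
\item[(ii)] $\cA_i$ and $\cW_i$ are obtained from their slices at $t=0$ by attaching cells of dimension at least $n+1-d$.
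\end{enumerate}
By (ii), $H_j(\Omega)\to H_j(\cA_i)$ is bijective for $j<n-d$ and surjective for $j=n-d$. This map factors through $H_j(\cX_i)$, so (i) gives the first assertion.

Let $K_i$ be the kernel of the surjection $H_d(\Omega)\to H_d(\cA_i)$. The group $H_d(\cX_{i+1})$ is free by (i), so $K_{i+1}$ contains every element that has a nonzero multiple in $K_i$. By the choice of $N$, two consecutive kernels have the same rank. The larger one then has torsion-free quotient. So we may fix $i$ for which $H_d(\cA_i)$ is free.

Now let $d\geq2$. By (ii), $\cW_i$ is connected and simply connected. It is a cobordism between the frontiers of $\cX_i$ and $\cA_i$, and it is a product along $\set{t=0}$. Take a handle decomposition of it on the frontier of $\cX_i$, ordered by index. Consider a level above all handles of index at most $d$ and below all handles of index at least $d+2$. The manifold $\cW_i$ is obtained from such a level by attaching cells of dimension at least $3$. So every such level is connected and simply connected.

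Let $\cX'$ be the union of $\cX_i$ and the handles of index at most $d$. The group $H_d(\cX')$ is free. The $(d+1)$-handles define a map $\mathbb Z^r\to H_d(\cX')$ with cokernel $H_d(\cA_i)$. After handle slides, some of them map to a basis of the image. Let $\cA$ be the union of $\cX'$ and those handles, and let $W$ be its frontier. Then $H_j(\cA)=0$ for $j>d$, and $H_j(\cA)\cong H_j(\cA_i)$ for $j\leq d$. Together with what was shown above, this gives
$$
H^j(\cA)=0\ \mbox{ for }j>d,\qquad H_j(\cA,\Omega)=0\ \mbox{ for }j\leq n-d .
$$
By duality, $H^{j+1}(\cA,W)\cong H_{n+1-j}(\cA,\Omega)=0$ for $j>d$. The exact sequence of the pair $(\cA,W)$ finishes the proof.
\end{proof}

The next lemma is a form of embedded Morse theory; compare \cite{Sharpe}.

\begin{lem}\label{GrowLem}
Let $n\geq6$ and $2\leq d\leq\frac n2$. Let $W\subset\D$ be a compact hypersurface that meets $\partial\D$ transversally along $\partial W=\Sigma\subset\R^{n+1}$. If $W$ and $\Sigma$ are connected and simply connected, and $H^j(W)=0$ for $j>d$, then $\hd(\Sigma)\leq d$.
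\end{lem}

\begin{proof}
We enlarge a ball $\D_0\subset\Int\D$ in steps, starting from a small ball about a point of $W$. Write $W_0=W\cap\D_0$ and $\Sigma_0=\partial W_0$. At each stage $W_0$ will be a disk with handles of index between $2$ and $d$ attached. The hypersurface $\Sigma_0\subset\partial\D_0$ will be obtained from an equator by surgeries of the same indices.

Let $E=\D\setminus\Int\D_0\cong\Sp^{n+1}\times[0,1]$ and $W'=W\cap E$. Let $\cA',\cB'$ be the sides of $W'$ in $E$, and let $A_0,B_0$ be their intersections with $\partial\D_0$. The cores of the handles have codimension at least $3$ in $W$, so $W'$ and $\Sigma_0$ are connected and simply connected. By van Kampen's theorem, so are $\cA'$, $\cB'$, $A_0$ and $B_0$. Since $H_*(E,\partial\D_0)=0$, the Mayer--Vietoris sequence gives
\begin{equation}\label{SplitEqn}
H_*(W,W_0)\cong H_*(W',\Sigma_0)\cong H_*(\cA',A_0)\oplus H_*(\cB',B_0).
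\end{equation}

These groups vanish in degrees $0$ and $1$. Suppose they vanish in degrees less than $j$ but not in degree $j$, where $2\leq j\leq d$. Choose a nonzero class $\xi$ of degree $j$ in one of the summands, say the first. By the Hurewicz theorem and general position, $\xi$ is represented by an embedded disk $(D,\partial D)\subset(W',\Sigma_0)$, and this disk is trivial in $\pi_j(\cB',B_0)$. So there is a map of a $(j+1)$-dimensional half-ball $\Delta$ into $\cB'$, with one face equal to $D$ and the other face $D'$ in $B_0$. By general position it is an embedding near $\partial\Delta$. As $2(j+1)\leq n+2$ and $\cB'$ is simply connected, Whitney's theorem lets us make it an embedding, with interior in $\Int\cB'$.

Push $\partial\D_0$ across $\Delta$. This attaches to $W_0$ a $j$-handle with core $D$, and it changes $\Sigma_0\subset\partial\D_0$ by the $j$-surgery along $D'$. The group $H_j(W,W_0)$ is replaced by its quotient by $\xi$, and the lower groups remain zero. Finitely many such steps kill $H_j(W,W_0)$. We do this for $j=2,\dots,d-1$.

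At that point $W_0$ has only handles of index less than $d$, so $H^i(W,W_0)=0$ for $i>d$. Thus $H_d(W,W_0)$ is free and all other homology groups of the pair vanish. For $j=d$ we always choose $\xi$ primitive, which preserves this property. We end with $H_*(W,W_0)=0$.

Now $W'$ is a simply connected h-cobordism. By \eqref{SplitEqn}, so are $\cA'$ and $\cB'$ relative to $W'$. Apply the h-cobordism theorem \cite{Smale} to $W'$, and then its relative version to $\cA'$ and $\cB'$. It follows that the pairs $(\partial\D,\Sigma)$ and $(\partial\D_0,\Sigma_0)$ are diffeomorphic.

So surgeries of index between $n+1-d$ and $n-1$ transform $\Sigma$, inside $\R^{n+1}\cup\set\infty$, into a sphere that bounds a ball on each side. By general position their disks miss $\infty$. Reversing them gives $\hd(\Sigma)\leq d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{SimplyProp}]
If $d\geq2$, combine Lemmas \ref{FillLem} and \ref{GrowLem}. Let $d\leq1$. By van Kampen's theorem $\Omega$ is simply connected, and Lemma \ref{FillLem} gives $H_j(\Omega)=0$ for $1<j<n-1$. The group $H_{n-1}(\Omega)$ is a summand of $H_{n-1}(\Sigma)=0$, and $H_n(\Omega)=0$ because $\Sigma$ is connected. So $\Omega$ is contractible with simply connected boundary. It is a ball by \cite{Smale}, and $\hd(\Sigma)=0$.
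\end{proof}

\section{Proof of main theorems}\label{ProofSec}

\begin{proof}[Proof of Theorems \ref{UpperThm} and \ref{MainThm}]
Let $d_0=\hd(\Sigma)$. By Proposition \ref{ElimProp}, $d_0\leq n-1$. Apply Proposition \ref{SurgeryProp} to each surgery in a sequence from $\emptyset$ to $\Sigma$ with indices at most $d_0$. This gives $\lambda_*[\Sigma]\leq\lambda_{n-d_0}\leq\lambda_1$. So Theorem \ref{UpperThm} and the inequality in Theorem \ref{MainThm} hold.

If $d_0=0$, equality follows from \cite{BWInvent,Zhu}. Suppose that $d_0\geq1$ and that the inequality is strict. After an isotopy, \eqref{HypEqn} holds with $d=d_0-1$. We derive the contradiction $\hd(\Sigma)\leq d$ in each of the three cases.

Let $n\leq5$. By Theorem \ref{CMSThm} and \eqref{BiLipEqn}, we may assume that $\Sigma$ has a cylindrical flow. Take a generic $u$ from Proposition \ref{FlowProp}. As $t$ decreases from $T$ to $0$, the zero set of $u(\cdot,t)$ passes from $\emptyset$ to $\Sigma$. All its critical points are admissible, so it undergoes only surgeries of index at most $d$.

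Let $n\geq6$. If $2d_0\geq n+3$, then $2d\geq n+1$ and $d\geq4$, so Proposition \ref{LargeProp} applies. Otherwise $2d\leq n$ and $\Sigma$ is simply connected, so Proposition \ref{SimplyProp} applies.
\end{proof}

\appendix
\section{A rigidity lemma for singular self-shrinkers}
The following was used in Lemma \ref{AncientLem}. It is essentially contained in the work of Zhu \cite{Zhu}, and we give a short proof for entropy below two. All integrals are taken with the weight $e^{-|x|^2/4}$.

\begin{lem}\label{ShrinkerLem}
Let $\Gamma$ be a self-shrinking integral $m$-varifold in $\R^{m+1}$ that is cyclic mod $2$ and has entropy in $(1,2)$. If
\begin{equation}\label{StabEqn}
\int|A|^2\phi^2\leq\int|\nabla\phi|^2+\tfrac12\phi^2
\end{equation}
for all Lipschitz $\phi$ with compact support in $\reg\Gamma$, then $\Gamma$ is a cylinder.
\end{lem}

\begin{proof}
Recall from \cite[Section 2]{CMS} that $\reg\Gamma$ is connected and $\dim\sing\Gamma\leq m-3$. All iterated tangent cones of $\Gamma$ are cyclic and have density less than two. So the convergence to them is smooth on their regular parts, and \eqref{StabEqn} rescales to the stability inequality there. Dimension reduction and Simons' theorem \cite{Simons} give $\dim\sing\Gamma\leq m-7$.

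Let $P=|\nabla A|^2-|\nabla|A||^2$, which equals $|A|^2|\nabla(A/|A|)|^2$ where $A\neq0$. Simons' identity and the refined Kato inequality \cite[Section 10]{CM} give
$$
|A|\,\cL|A|=\tfrac12|A|^2-|A|^4+P,\qquad|\nabla|A||^2\leq C(P+|\nabla H|^2),
$$
and the shrinker equation gives $|\nabla H|\leq\frac12|x||A|$. Inserting $|A|\phi$ in \eqref{StabEqn} and integrating by parts yields
\begin{equation}\label{PEqn}
\int P\phi^2\leq\int|A|^2|\nabla\phi|^2 .
\end{equation}
The same test function, combined with the Kato inequality and \eqref{PEqn}, yields
$$
\int|A|^4\phi^2\leq C\int|A|^2\big(|\nabla\phi|^2+(1+|x|^2)\phi^2\big).
$$
Replace $\phi$ by $\phi^2$ and use the Cauchy--Schwarz inequality to get
$$
\int|A|^4\phi^4\leq C\int|\nabla\phi|^4+(1+|x|^4)\phi^4 .
$$

The area ratios of $\Gamma$ are bounded and its singular set has codimension greater than four. So there are cutoff functions $0\leq\phi_i\leq1$ with $\phi_i\to1$ on $\reg\Gamma$ and $\int|\nabla\phi_i|^4\to0$. Hence $\int|A|^4<\infty$, and then \eqref{PEqn} gives $P\equiv0$.

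Thus $A/|A|$ is parallel where it is defined. By analyticity, $H^2=c|A|^2$ on $\reg\Gamma$ for a constant $c$. If $c>0$, then $|A|\leq C|x|$. If $c=0$, then the Kato inequality shows that $|A|$ is constant. In both cases $|A|$ is locally bounded, so every iterated tangent cone has flat regular part. By dimension reduction $\Gamma$ is smooth.

Finally, \eqref{StabEqn} says that the lowest eigenvalue of the stability operator of $\Gamma$ is at least $-1$. By \cite[Section 9]{CM}, $H$ does not change sign. As $\Gamma$ is not flat, it is a cylinder by \cite[Theorem 10.1]{CM}.
\end{proof}

\end{document}
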